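\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introformula}{Theorem~\ref{thm:formula}}
\newtheorem*{introalgorithm}{Theorem~\ref{thm:algorithm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tw}{tw}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SC}{\mathcal S}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\hd}{\hat d}

\begin{document}

\title{A Distance Formula for $\Out(F_3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
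The hierarchies of Masur and Minsky estimate word length in the mapping class group and construct quasigeodesics there. We obtain both for the word metric of $\Out(F_3)$. The length of an outer automorphism is comparable to a sum of three terms: a distance in the sphere complex, a sum of subsurface distances in twice-punctured tori, and the size of the smallest integer solution of one equation in Nielsen twists. We also give a polynomial-time algorithm which turns any word into a uniform quasigeodesic, and so computes word length up to a constant factor. The proofs combine projections to complements of spheres with a linear bound on the solutions of twist equations, which holds in every rank.
\end{abstract}

\maketitle

\section{Introduction}

Much of the large-scale geometry of the mapping class group rests on the distance formula of Masur and Minsky \cite{MM}. One joins two markings by a geodesic in the curve complex, fills in the complement of each curve on it recursively, and obtains a path whose length is within a constant factor of the word distance. Sabalka and Savchuk \cite{SS} introduced submanifold projection in the hope of carrying this out for $\Out(F_n)$, and named a hierarchy machine for estimating distances as the eventual aim.

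Several of the ingredients are available. The sphere complex is hyperbolic \cite{HM1}, and surgery paths are unparametrized quasigeodesics in it \cite{HiHo}. Sphere stabilizers are Lipschitz retracts \cite{HM2,HaHe1}, and there are projections to subfactors and to submanifolds \cite{BF,SS,HaHe2}. There are also serious obstacles. Already $\Out(F_3)$ has exponential Dehn function \cite{BV,HV}, so it is neither automatic nor hierarchically hyperbolic. Qing and Rafi \cite{QR} showed that neither Stallings folding nor greedy folding produces quasigeodesics of $\Out(F_n)$ in general, and that quasigeodesics can be forced to backtrack in a free factor. To our knowledge there has been no formula, and no polynomial-time procedure, giving word length up to a constant factor in $\Out(F_n)$ for any $n\ge3$.

In this paper we give both for $n=3$. The problem for $n\geq 4$ remains open.

To state the results we need some notation. Let $F=\langle a,b,c\rangle$ and $\Gamma=\Out(F)$. Let $W$ be the group of signed permutations of the basis, let $X$ consist of $W$ and the Nielsen moves, and let $|\cdot|$ be word length with respect to $X$. Let $P$ be the stabilizer of the conjugacy class of $\langle a,b\rangle$. It is the stabilizer of a nonseparating sphere in $M_3=\#^3S^2\times S^1$, and a shortest factorization
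\[
\phi=s_1s_2\cdots s_k,\qquad s_j\in P\cup W,
\]
is the algebraic form of a geodesic in the sphere complex.

An element $p\in P$ determines two mapping classes $p^+,p^-$ of the twice-punctured torus, one for each side of the sphere. Fix a marking $\mu$ of this surface and a large threshold $K$, and put
\begin{equation}\label{eq:norm}
\|p\|=\sum_Y\,[d_Y(\mu,p^+\mu)]_K+\sum_Y\,[d_Y(\mu,p^-\mu)]_K .
\end{equation}
Here $Y$ runs over the essential subsurfaces, and $[t]_K$ is $t$ if $t\ge K$ and $0$ otherwise.

A \emph{twist word} of \emph{size} $r$ is an expression $x_1^{k_1}\cdots x_r^{k_r}$ with $x_i\in X$ and $k_i\in\Z$. Its \emph{weight} is $\sum|k_i|$. A geodesic in the sphere complex turns out to locate an efficient path in $\Gamma$ up to twist words of bounded size. We therefore remove a bounded number of twists from the two ends of each $s_j$, leaving a \emph{core} $q_j\in P$. We let $\tw(\phi)$ be the least total weight of twist words $\tau_j$, of a fixed bounded size, such that
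\[
\phi=\tau_0\,q_1\,\tau_1\,q_2\cdots q_k\,\tau_k .
\]
See Definition~\ref{def:core} for the details.

\begin{introformula}[Distance Formula]
There is a constant $C$ such that, for every $\phi\in\Out(F_3)$, every shortest factorization of $\phi$ and every choice of cores,
\[
\frac1C\,|\phi|\ \le\ k+\sum_{j=1}^k\|q_j\|+\tw(\phi)\ \le\ C\,|\phi| .
\]
\end{introformula}

The first two terms are of Masur--Minsky type. The third is a minimum, because twisting can be moved along a path. For example, let $\theta\colon(a,b,c)\mapsto(a,bc,b)$ and $\tau\colon(a,b,c)\mapsto(a,ba^m,ca^m)$. Then $\psi=\tau\theta\tau^{-1}$ sends $(a,b,c)$ to $(a,ba^mc,b)$. Spelling $\psi^l$ one factor at a time uses $lm$ twists about $a$, whereas $\tau\theta^l\tau^{-1}$ uses $4m$. The minimum is tractable because there are only boundedly many unknown integers at each step of the geodesic. This gives our second theorem.

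\begin{introalgorithm}
There are a constant $C$ and a polynomial-time algorithm with the following property. Given a word in $X$, the algorithm returns a word for the same element of $\Out(F_3)$, every subword $w$ of which has at most $C|w|$ letters.
\end{introalgorithm}

Here $|w|$ is the word length of the element represented by $w$. The running time is polynomial in the length of the input word, although the images of the basis may be exponentially long.

The proofs have three ingredients. First, two nonconjugate rank two free factors of $F_3$ meet in a cyclic group. Hence the projection of one sphere to the complement of another is well defined up to twists, and quasigeodesics in the sphere complex fellow travel up to twists. This resembles the relative hyperbolicity of low complexity pants graphs found by Brock and Masur \cite{BM}, and our proof adapts Osin's isolated component argument \cite{Osin}.

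Second, a solvable equation in a bounded number of twists has a solution which is linear in the lengths of its constants. Bounds of this kind are known for loxodromic elements of acylindrically hyperbolic groups \cite{BB}, but Nielsen twists are not loxodromic. Our argument follows the idea of Bulitko's lemma on word equations (see \cite{KP}).

Third, surgery toward a sphere system never increases the distance to that system in the spine of outer space. This is a form of the combing arguments of \cite{HV,HiHo}. It lets us pull a word geodesic onto a geodesic of the sphere complex at a linear cost.

The plan is as follows. Section~\ref{sec:complex} describes the sphere complex and the group $P$. Sections~\ref{sec:projection}, \ref{sec:equations} and~\ref{sec:surgery} supply the three ingredients in turn. The distance formula is proved in Section~\ref{sec:formula}, and the algorithm is given in Section~\ref{sec:algorithm}. The last section explains what is missing in higher rank.

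\section{The Sphere Complex and Its Stabilizers}\label{sec:complex}

A \emph{Nielsen move} replaces one basis element $x$ by $xy$ or $yx$, where the \emph{multiplier} $y$ is another basis element or its inverse. Multiplying $\phi$ on the right by an element of $X$ performs the corresponding move on the basis $\phi(a),\phi(b),\phi(c)$. We put $d(g,h)=|g^{-1}h|$. We write $A\preceq B$ if $A\le CB$ for a constant $C$ depending only on the parameters named in the statement at hand, and $A\asymp B$ if $A\preceq B\preceq A$.

Let $G=\langle a,b\rangle$. Every element of $P$ has a representative which restricts to some $\theta\in\Aut(G)$ and sends $c$ to $uc^{\pm1}v$ with $u,v\in G$. Thus $X_P=X\cap P$ generates $P$. Let $|\cdot|_P$ be the associated word length. Let $\T_r\subset\Gamma$ be the set of values of twist words of size at most $r$, and let $\T_r^P\subset P$ be the set of values of those which use only $X_P$.

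Let $\hG$ be the Cayley graph of $\Gamma$ with respect to $P\cup W$, with metric $\hd$. The \emph{label} of an edge from $g$ to $h$ is $g^{-1}h$. An edge \emph{lies in} a left coset of $P$ if both of its endpoints do. Each Nielsen move is conjugate into $X_P$ by an element of $W$. So every power of a generator is spelled by a path of length at most $3$ in $\hG$, whose labels are elements of $W$ or powers of elements of $X_P$.

Let $\SC$ be the sphere complex of $M_3$, which is also the free splitting complex of $F$.

\begin{proposition}\label{prop:hyperbolic}
An orbit map $\hG\to\SC$ is a quasi-isometry. In particular, $\hG$ is hyperbolic.
\end{proposition}

\begin{proof}
The group $\Gamma$ acts on the connected complex $\SC$ with finitely many orbits of edges. The two orbits of vertices are represented by the splittings $G*_1$ and $G*\langle c\rangle$, whose stabilizers are $P$ and a subgroup of $P$. The \v Svarc--Milnor argument gives the first claim, and \cite{HM1} gives the second.
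\end{proof}

For $p\in P$ represented by $\theta,u,v$ as above, define
\[
p^+=\ad(u^{-1})\,\theta,\qquad p^-=\ad(v)\,\theta,
\]
where $\ad(g)(x)=gxg^{-1}$. These elements of $\Aut(G)$ do not depend on the representative. The group $\Aut(G)$ has finite index in the extended mapping class group of the twice-punctured torus, so \eqref{eq:norm} makes sense. We take $K$ large enough for the Masur--Minsky formula \cite[Theorem 6.12]{MM}, which says that
\[
1+|\alpha|_{\Aut(G)}\asymp1+\sum_Y[d_Y(\mu,\alpha\mu)]_K\qquad\text{for }\alpha\in\Aut(G).
\]

\begin{proposition}\label{prop:P}
For $p\in P$ we have $1+|p|_P\asymp1+\|p\|$. Given a word in $X_P$ for $p$, one can compute in polynomial time a word in $X_P$ for $p$ of length $\preceq1+|p|_P$.
\end{proposition}

\begin{proof}
On the index two subgroup where $c\mapsto ucv$, the map $p\mapsto(p^+,p^-)$ is an isomorphism onto the group of pairs of automorphisms of $G$ with the same outer class. Choose a free subgroup of finite index in $\Out(G)=\mathrm{GL}_2(\Z)$ and lift it to $H<\Aut(G)$. Let $A_0=G\rtimes H$, and let $\sigma\colon A_0\to H$ be the retraction. The pairs $(\alpha,\beta)\in A_0^2$ with $\sigma(\alpha)=\sigma(\beta)$ form a subgroup of finite index in $P$, and it suffices to treat this subgroup.

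The maps $i^+(\alpha)=(\alpha,\sigma(\alpha))$ and $i^-(\beta)=(\sigma(\beta),\beta)$ are homomorphisms, and
\[
(\alpha,\beta)=i^+\bigl(\alpha\,\sigma(\alpha)^{-1}\bigr)\;i^-(\beta).
\]
Homomorphisms of finitely generated groups are Lipschitz. So the length of $(\alpha,\beta)$ is comparable to the sum of the lengths of $\alpha$ and $\beta$, which proves the first claim. The group $A_0$ is automatic \cite{Mosher}, so it has quasigeodesic normal forms computable in quadratic time \cite{Epstein}. Substituting the normal forms of $\alpha$ and $\beta$ in the displayed identity proves the second claim.
\end{proof}

\section{Submanifold Projection}\label{sec:projection}

We need a projection to the complement of a nonseparating sphere which remembers a whole marking of that complement. We use a retraction of the kind constructed by Handel and Mosher \cite{HM2}, and include the construction because we need an additional property of it.

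We regard a sphere system as a free splitting, that is, a minimal $F$-tree with trivial edge stabilizers, up to subdivision. Passing to a subsystem corresponds to collapsing edges. Each edge divides $\partial F$ into two parts, and a collapse does not change this partition for the edges which survive. Call a splitting \emph{proper} if the action is free. For $\phi\in\Gamma$ let $T_\phi$ be the Cayley tree of the basis $\phi(a),\phi(b),\phi(c)$. Let $S_G$ be the splitting $G*_1$.

Suppose that a proper splitting $T$ collapses to $S_G$. Call the surviving edge of $T/F$ the \emph{$c$-edge}. A \emph{frame} of $T$ is an element $p\in P$ such that $T$ collapses to $T_p$. One obtains a frame by collapsing a maximal tree of $T/F$ which avoids the $c$-edge. There are finitely many types of quotient graphs, so any two frames of $T$ are at uniformly bounded distance in $P$.

\begin{lemma}\label{lem:slides}
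There is $r$ with the following property. Let $S$ be a free splitting which collapses to $S_G$ and whose vertex groups are trivial or cyclic. If $p,p'$ are frames of proper splittings $T,T'$ which collapse to $S$, then $p^{-1}p'\in\T^P_r$.
\end{lemma}

\begin{proof}
The preimage in $T/F$ of a vertex of $S/F$ is a connected graph of rank at most one. Collapsing a maximal tree in each preimage changes frames by a bounded amount. So assume that each preimage is a point or a loop, and likewise for $T'$.

Then $T$ and $T'$ are both obtained from $S$ by replacing each vertex with nontrivial stabilizer by a line, and attaching the adjacent half-edges equivariantly to vertices of that line. There are at most twelve orbits of half-edges. Hence $T'/F$ is obtained from $T/F$ by at most twelve operations, each of which slides one half-edge some number $k$ of times around a loop at its vertex.

Consider one such operation. Choose a maximal tree avoiding the $c$-edge, and base the fundamental group at the vertex of the loop. This gives a frame in which the loop is one of the first two basis elements, say $y$. The slide multiplies each of the other two basis elements, on each side, by $1$ or $y^{\pm k}$. So it changes the frame by an element of $\T_4^P$.
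\end{proof}

Let $T$ be a free splitting in which $G$ fixes no point, and let $T^G$ be the minimal $G$-subtree. Let $o^\pm$ be the vertex of $T^G$ which lies on the same side of every edge of $T^G$ as the point $c^{\pm\infty}\in\partial F$. If $T$ is proper, this is the projection of the end $c^{\pm\infty}\notin\partial G$. In general it is the image of the corresponding vertex in any proper splitting which collapses to $T$.

\begin{definition}[The Projection Map $\pi$]
Let $\Pi(T)$ be the tree obtained from the forest $F\times_GT^G$ by joining $(g,o^+)$ to $(gc,o^-)$ by an edge for each $g\in F$. For $\phi\in\Gamma$, let $\pi(\phi)\in P$ be a frame of $\Pi(T_\phi)$. If $p\in P$ then $\Pi(T_p)=T_p$, and we choose $\pi(p)=p$.
\end{definition}

The splitting $\Pi(T)$ collapses to $S_G$, and its vertex groups are conjugates of intersections of $G$ with vertex groups of $T$. If $T$ collapses to $S$ and $G$ fixes no point of $S$, then $T^G$ collapses to $S^G$ and so $\Pi(T)$ collapses to $\Pi(S)$.

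\begin{proposition}\label{prop:projection}
The retraction $\pi\colon\Gamma\to P$ has the following properties.
\begin{enumerate}
\item \textbf{Lipschitz}: $|\pi(g)^{-1}\pi(h)|_P\preceq d(g,h)$. In particular $|p|_P\asymp|p|$ for $p\in P$.
\item \textbf{Bounded up to Twists}: There is $r_0$ such that $\pi(g)^{-1}\pi(h)\in\T^P_{r_0}$ whenever $g,h$ are adjacent in $\hG$ and are not both in $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $g^{-1}h\in X$, then $T_g$ and $T_h$ are collapses of one proper splitting $T$. So $\pi(g)$ and $\pi(h)$ are both frames of $\Pi(T)$. This proves (1), and also (2) for edges with label in $W$.

Suppose that $g,h\in\psi P\ne P$. Then $T_g$ and $T_h$ collapse to $\psi S_G$, whose vertex groups are the conjugates of $\psi(G)$. The intersection of $G$ with such a conjugate is a free factor of both. If it had rank two it would equal both, and $\psi$ would lie in $P$. So $\Pi(\psi S_G)$ is defined and has trivial or cyclic vertex groups. Now apply Lemma~\ref{lem:slides}.
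\end{proof}

For each left coset $Q$ of $P$, choose $g\in Q$ and put $\pi_Q(h)=g\,\pi(g^{-1}h)$. Applying the proposition to the edges of a path one at a time gives the following.

\begin{corollary}\label{cor:path}
If a path of length $N$ in $\hG$ joins $g$ to $h$, then $\pi_Q(g)^{-1}\pi_Q(h)$ is a product of at most $r_0N$ factors. Each factor is a power of an element of $X_P$, or the label of an edge of the path which lies in $Q$. In particular:
\begin{enumerate}
\item if no edge of the path lies in $Q$, then $\pi_Q(g)^{-1}\pi_Q(h)\in\T^P_{r_0N}$;
\item if $g^{-1}h\in\T_s$, then $\pi_Q(g)^{-1}\pi_Q(h)\in\T^P_{3r_0s}$.
\end{enumerate}
\end{corollary}

A path $v_0,\dots,v_l$ in $\hG$ is a \emph{$\lambda$-quasigeodesic} if $|i-j|\le\lambda\,\hd(v_i,v_j)+\lambda$ for all $i,j$. It is \emph{reduced} if its vertices are distinct and only consecutive ones are adjacent. Geodesics are reduced, and a reduced path has at most one edge in each coset of $P$.

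\begin{theorem}[Fellow Traveling up to Twists]\label{thm:fellow}
For every $\lambda$ there is $r$ such that the following holds. Let $u,v$ be $\lambda$-quasigeodesics in $\hG$ with the same endpoints, and let $u$ be reduced. Then every vertex of $u$ lies in $y\T_r$ for some vertex $y$ of $v$.
\end{theorem}

\begin{proof}
By hyperbolicity, the vertex sets of $u$ and $v$ are at Hausdorff distance at most an integer $D=D(\lambda)$. Let $x$ be a vertex of $u$. Let $\omega$ be a shortest path from $x$ to the vertex set of $v$, and let $y$ be its endpoint.

Travel along $u$ from $x$ in each direction until the first vertex $x^\pm$ which is at distance $2D+2$ from $x$ or is an endpoint of $u$. Join $x^\pm$ to a nearest vertex $y^\pm$ of $v$ by a geodesic $\omega^\pm$. Either $\omega^\pm$ is trivial, or all of its vertices are at distance at least $D+2$ from $x$. For each sign, the paths $\omega$ and $\omega^\pm$ and the arcs of $u$ and $v$ between them form a cycle whose length is bounded in terms of $\lambda$.

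Let $e$ be an edge of $\omega$ which lies in a coset $Q$. Then $Q$ is contained in the $D$-ball about $x$, so it contains no edge of $\omega^\pm$. It contains no other edge of the geodesic $\omega$. Since $u$ is reduced, we can choose the sign so that $Q$ contains no edge of the arc of $u$ from $x$ to $x^\pm$.

If $Q$ misses $v$, then $e$ is the only edge of this cycle in $Q$. By Corollary~\ref{cor:path}(1), its label is a twist word of bounded size.

If $Q$ meets $v$, then $e$ is the last edge of $\omega$, because $\omega$ is shortest. Replace its endpoint $y$ by a vertex of $v\cap Q$ which is closest to $y^\pm$ along $v$. The modified cycle still has bounded length, and the new last edge is its only edge in $Q$. So the label of that edge is a twist word of bounded size.

All remaining labels of $\omega$ lie in $W$. Since $\omega$ has at most $D$ edges, the theorem follows.
\end{proof}

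\section{Twist Equations}\label{sec:equations}

Projection controls the size of twist words, and says nothing about their weight. In this section we show that the weight can always be reduced. The argument works in $\Out(F_n)$ for any $n\ge2$, with $X$ and $W$ defined as before.

\begin{theorem}\label{thm:equations}
For all $n$ and $r$ there is $C$ with the following property. Let $g_0,\dots,g_r\in\Out(F_n)$ and $t_1,\dots,t_r\in X$. If the equation
\[
g_0\,t_1^{k_1}g_1\cdots t_r^{k_r}g_r=1
\]
has a solution in integers, then it has one with $|k_i|\le C\bigl(1+\sum_j|g_j|\bigr)$ for all $i$.
\end{theorem}

\begin{proof}
If $t_i\in W$, reduce $k_i$ modulo the order of $t_i$ and absorb $t_i^{k_i}$ into the constants. So assume that all $t_i$ are Nielsen moves. Put $m=1+\sum|g_j|$, and take a solution in which some exponent exceeds $Cm$ in absolute value, where $C$ is determined below. We will produce a solution with fewer such exponents. The theorem then follows by repetition.

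Permute the equation cyclically so that it begins with one of the large powers, and spell each $g_j$ by a geodesic word. The equation now describes a sequence of ordered bases
\[
z_0,z_1,\dots,z_N=uz_0u^{-1},\qquad N\le m+r,
\]
where $z_0$ is the standard basis and $u\in F_n$. Each step is a signed permutation, or replaces an element $x$ of the current basis by $xy^k$ or $y^kx$. Here $y$ is the multiplier, and $k$ is $1$ or one of the $k_i$. Let $a$ be the standard generator such that the first multiplier is $a^{\pm1}$. Let $I$ be the set of those $i$ for which the multiplier of the step $t_i^{k_i}$ is conjugate to $a^{\pm1}$, and put $\mathbf k=(k_i)_{i\in I}$. We will replace $\mathbf k$ by a vector with entries at most $Cm$ in absolute value, and keep all other exponents.

By the \emph{$a$-exponents} of $g\in F_n$ we mean the exponents of the maximal powers of $a$ in its reduced word in the basis $z_0$.

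\smallskip
\emph{Step 1: locating the $a$-exponents.} Put $M=2N+3$ and
\[
E=\bigl\{\epsilon\cdot\mathbf k+\kappa:\ \epsilon\in\{-1,0,1\}^I,\ \kappa\in\Z,\ |\kappa|\le M\bigr\}.
\]
Call $g$ \emph{admissible} if all its $a$-exponents lie in $E$. We claim that every element of length at most two in some basis $z_j$ is admissible.

We measure twisting about $a$ in the spirit of \cite{Alibegovic,CP}. Given a basis, choose an edge $e$ on the axis of $a$ in its Cayley tree. Number the complementary components of the edges $a^le$, $l\in\Z$, consecutively, so that $a$ raises the number by one. This assigns an integer $\eta(g)$ to each vertex $g\in F_n$. We call $\eta$ a \emph{height function} for the basis. It changes by at most one along an edge. Two height functions for the same basis differ by a constant plus a function with values in $\{0,1\}$.

Consider one step of the sequence. A signed permutation does not change the tree. If the step has multiplier $y$, then collapsing the $y$-edges of the two Cayley trees gives the same tree, with vertex set $F_n/\langle y\rangle$. If $y$ is not conjugate to $a^{\pm1}$, then $a$ has an axis in the collapsed tree, so the two bases have a common height function. If $a=vy^{\pm1}v^{-1}$, then in either basis a height function is given, up to sign, by the exponent of the initial power of $y$ in $v^{-1}g$. Rewriting in the new basis changes this exponent by $0$ or by $\pm k$, with a sign that depends only on the step.

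Add these changes along the sequence. For height functions $\eta_0,\eta_j$ of $z_0,z_j$ and any $g,g'\in F_n$, we get
\[
\eta_0(g')-\eta_0(g)=\eta_j(g')-\eta_j(g)+\epsilon\cdot\mathbf k+\kappa,\qquad \epsilon\in\{-1,0,1\}^I,\quad|\kappa|\le2N+1 .
\]
Now let $w$ have length at most two in $z_j$, and let $w=w_1a^lw_2$ display a maximal power of $a$ in the basis $z_0$. Take $g=w_1^{-1}$ and $g'=gw=a^lw_2$. The left side is $l$, and $|\eta_j(g')-\eta_j(g)|\le2$. So $l\in E$, as claimed.

\smallskip
\emph{Step 2: choosing new exponents.} Let $J$ be the set of $\epsilon\in\{-3,\dots,3\}^I$ with $|\epsilon\cdot\mathbf k|\le3M$. The homomorphism $\Z^I\to\Z^J$ given by $\mathbf l\mapsto(\epsilon\cdot\mathbf l)_{\epsilon\in J}$ has a linear section over its image. For fixed $r$ there are finitely many possibilities for $J$. Hence there is $\mathbf k'\in\Z^I$, with entries $\preceq M$ in absolute value, such that $\epsilon\cdot\mathbf k'=\epsilon\cdot\mathbf k$ for all $\epsilon\in J$. Since $M\preceq m$, we can choose $C$ so that $|k'_i|\le Cm$.

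Define $f\colon E\to\Z$ by $f(\epsilon\cdot\mathbf k+\kappa)=\epsilon\cdot\mathbf k'+\kappa$. If three expressions $\epsilon\cdot\mathbf k+\kappa$ sum to zero, then the sum of their vectors $\epsilon$ lies in $J$, so the three corresponding values also sum to zero. It follows that $f$ is well defined and odd, and that
\[
f(l+l')=f(l)+f(l')\qquad\text{whenever }l,\ l',\ l+l'\in E .
\]
Moreover $f(1)=1$, and $f(k_i)=k_i'$ for $i\in I$.

\smallskip
\emph{Step 3: substituting.} For admissible $g$, let $\bar g\in F_n$ be obtained by replacing each maximal power $a^l$ in $g$ by $a^{f(l)}$. This operation commutes with inversion, and
\begin{equation}\label{eq:mult}
\overline{gg'}=\bar g\,\bar g'\qquad\text{whenever $g$, $g'$ and $gg'$ are admissible.}
\end{equation}
Indeed, write $F_n=\langle a\rangle*F_{n-1}$. Multiplying two normal forms cancels some pairs of inverse syllables and then merges at most one pair, and $f$ respects both operations.

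Let $y$ be the multiplier and $k$ the exponent of a step. Suppose first that $y$ is not conjugate to $a^{\pm1}$. Since $y$ is primitive, its cyclic reduction contains a letter other than $a^{\pm1}$. So every $a$-exponent of a positive power of $y$ is an $a$-exponent of $y^2$. All powers of $y$ are therefore admissible, and \eqref{eq:mult} gives $\overline{y^k}=\bar y^{\,k}$. Suppose next that $y=va^{\pm1}v^{-1}$, written in reduced form. Then $k\in E$, the element $y^k=va^{\pm k}v^{-1}$ is admissible, and $\overline{y^k}=\bar y^{\,f(k)}$.

By \eqref{eq:mult}, the tuples $\bar z_0=z_0,\bar z_1,\dots,\bar z_N$ are related by the original steps, except that $k_i$ is replaced by $k_i'$ for $i\in I$. If $b\ne a$ is a standard generator, then every $a$-exponent of $u$ is an $a$-exponent of $ubu^{-1}\in z_N$. So $u$ is admissible, and inspection of the reduced words gives $\bar z_N=\bar uz_0\bar u^{-1}$. Thus the new exponents solve the equation.
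\end{proof}

We will use the theorem in the following form.

\begin{corollary}\label{cor:weights}
Suppose that $\phi=\tau_0g_1\tau_1\cdots g_l\tau_l$, where the $\tau_j$ are twist words of total size at most $r$. One can change their exponents, keeping their generators and preserving the equality, so that their total weight is $\preceq1+|\phi|+\sum|g_j|$. The constant depends only on $r$.
\end{corollary}

\section{Quasigeodesics: Surgery Paths}\label{sec:surgery}

The \emph{cost} of a path $v_0,\dots,v_l$ in $\hG$ is $\sum d(v_{i-1},v_i)$. In this section we join any two points by a quasigeodesic of $\hG$ whose cost is comparable to their word distance.

A sphere system is \emph{simple} if its complementary components are simply connected. Let $\K$ be the graph whose vertices are the simple systems, with edges given by inclusion. It is the $1$-skeleton of the spine of outer space, so an orbit map $(\Gamma,d)\to\K$ is a quasi-isometry \cite{Hatcher}.

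Let $Z$ be a sphere system in Hatcher normal form with respect to a system $\Sigma$. Let $\Delta\subset\Sigma$ be an innermost disk bounded by a circle of $Z\cap\Sigma$. \emph{Surgery} along $\Delta$ replaces the sphere containing $\partial\Delta$ by its two halves, each capped with a copy of $\Delta$. Parallel spheres are then identified. Surgery lowers the intersection number with $\Sigma$ and takes simple systems to simple systems \cite{Hatcher,HV}. Normal form is unique up to equivalence, so the possible results do not depend on the normal representative of $Z$. A \emph{surgery path} repeats this operation until the system is disjoint from $\Sigma$, and then passes to $\Sigma$.

\begin{theorem}[Hilion--Horbez {\cite[Theorem 1.2]{HiHo}}]\label{thm:HH}
Surgery paths are uniform unparametrized quasigeodesics in $\SC$.
\end{theorem}

The next lemma is the combing construction of \cite[Section 4]{HiHo}, applied to paths in $\K$.

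\begin{lemma}\label{lem:monotone}
Let $Z$ and $\Sigma$ be simple, and let $Z'$ be obtained from $Z$ by a surgery toward $\Sigma$. Then $d_\K(Z',\Sigma)\le d_\K(Z,\Sigma)$.
\end{lemma}

\begin{proof}
We induct on $m=d_\K(Z,\Sigma)$. If $m=0$ there is no surgery. Otherwise let $Y$ be a neighbor of $Z$ with $d_\K(Y,\Sigma)\le m-1$, and let $\Delta$ be the surgery disk.

Suppose that $Y\subset Z$. If $\partial\Delta$ lies on $Y$, let $Y'$ be the result of surgery on $Y$ along $\Delta$, and otherwise let $Y'=Y$. Then $Y'\subset Z'$, and $d_\K(Y',\Sigma)\le m-1$ by induction.

Suppose that $Z\subset Y$. Among the systems containing $Z$ and within $m-1$ of $\Sigma$, choose $Y$ with least intersection number with $\Sigma$. Put $Y$ in normal form, and use the induced normal form of $Z$. If the interior of $\Delta$ met $Y$, an innermost disk inside $\Delta$ would give a surgery on a sphere of $Y-Z$. The result would contain $Z$, would be within $m-1$ of $\Sigma$ by induction, and would have smaller intersection number. So $\Delta$ is innermost for $Y$. Surgery along it gives $Y'\supset Z'$, and again $d_\K(Y',\Sigma)\le m-1$.
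\end{proof}

\begin{corollary}\label{cor:sweep}
If $y$ is a vertex on a geodesic of $\hG$ from $g$ to $h$, then there is $z\in\Gamma$ with $\hd(z,y)\preceq1$ and $d(z,h)\preceq1+d(g,h)$.
\end{corollary}

\begin{proof}
Fix a simple system $Z_0$ and a surgery path from $gZ_0$ to $hZ_0$. By Theorem~\ref{thm:HH} and hyperbolicity, some system $Z$ on the path is uniformly close to $yZ_0$ in $\SC$. By Lemma~\ref{lem:monotone}, $d_\K(Z,hZ_0)\le d_\K(gZ_0,hZ_0)$. Choose $z$ with $zZ_0$ uniformly close to $Z$ in $\K$.
\end{proof}

Surgery paths themselves may be far too long. We use them only to find intermediate points, which we connect by the next proposition.

\begin{proposition}\label{prop:bounded}
For every $D$ there is $D'$ such that any $g,h$ with $\hd(g,h)\le D$ are joined in $\hG$ by a path of length at most $D'$ and cost at most $D'(1+d(g,h))$.
\end{proposition}

\begin{proof}
Take a geodesic from $g$ to $h$. Suppose that one of its edges lies in a coset $Q$ and has label $p$. No other edge lies in $Q$. Apply Corollary~\ref{cor:path}(1) to the parts of the geodesic before and after this edge. We get $p\in\T^P_{r_0D}\,q\,\T^P_{r_0D}$, where $q=\pi_Q(g)^{-1}\pi_Q(h)$. By Proposition~\ref{prop:projection}, $|q|\preceq d(g,h)$.

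Doing this for every such edge writes $g^{-1}h$ as a product of at most $D$ elements of $P$ of length $\preceq d(g,h)$ and of twist words of bounded total size. By Corollary~\ref{cor:weights} we can take their total weight to be $\preceq1+d(g,h)$. Spelling each power of a generator by at most three edges gives the path.
\end{proof}

\begin{theorem}[Efficient Paths]\label{thm:efficient}
There is $\lambda$ such that, for every $\phi\in\Gamma$, some reduced $\lambda$-quasigeodesic of $\hG$ from $1$ to $\phi$ has cost at most $\lambda|\phi|$.
\end{theorem}

\begin{proof}
Assume that $L=|\phi|\ge1$. Let $g_0,\dots,g_L$ be a word geodesic from $1$ to $\phi$, and let $\gamma_0,\dots,\gamma_k$ be a geodesic of $\hG$ with the same endpoints. Then $k\le3L$. Let $\gamma_{\nu(t)}$ be a vertex of $\gamma$ nearest to $g_t$ in $\hG$. By hyperbolicity there is an integer $D\geq 1$ with two properties. First, $|\nu(t+1)-\nu(t)|\le D$. Second, if $|\nu(s)-\nu(t)|\ge D$, then every geodesic of $\hG$ from $g_s$ to $g_t$ passes within $D$ of $\gamma_{\nu(t)}$.

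For $0\le j\le J=\lfloor k/2D\rfloor$, let $t_j$ be the first time at which $\nu(t)\ge2jD$. Then $t_0=0$ and $2jD\le\nu(t_j)\le(2j+1)D$. For $1\le j\le J$, Corollary~\ref{cor:sweep} applied to $g_{t_{j-1}}$ and $g_{t_j}$ gives $z_j$ with
\[
\hd(z_j,\gamma_{2jD})\preceq1,\qquad d(z_j,g_{t_j})\preceq1+t_j-t_{j-1}.
\]
Put $z_0=1$ and $z_{J+1}=\phi$. Then
\[
\sum_{j=1}^{J+1}d(z_{j-1},z_j)\le L+2\sum_{j=1}^Jd(z_j,g_{t_j})\preceq L .
\]
Consecutive points $z_j$ are uniformly close in $\hG$. Join them by the paths of Proposition~\ref{prop:bounded}. The concatenation has cost $\preceq L$. It is a uniform quasigeodesic, because its pieces have bounded length and $z_j$ is close to $\gamma_{2jD}$.

Finally, pass to a shortest subsequence of its vertices which is still a path from $1$ to $\phi$. This path is reduced, and neither its cost nor its quasigeodesic constant has increased.
\end{proof}

\section{The Distance Formula}\label{sec:formula}

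We first show that the word metric is coarsely additive along any geodesic of $\hG$, once each vertex has been adjusted by a bounded number of twists.

\begin{theorem}\label{thm:additive}
There is $r_1\geq 1$ with the following property. For every geodesic $\gamma_0,\dots,\gamma_k$ of $\hG$ there are $h_j\in\gamma_j\T_{r_1}$, with $h_0=\gamma_0$ and $h_k=\gamma_k$, such that
\[
\sum_{j=1}^kd(h_{j-1},h_j)\preceq d(\gamma_0,\gamma_k).
\]
\end{theorem}

\begin{proof}
Let $v$ be a path from $\gamma_0$ to $\gamma_k$ given by Theorem~\ref{thm:efficient}. By Theorem~\ref{thm:fellow} there are vertices $h_j\in\gamma_j\T_{r_1}$ of $v$, and we may take $h_0$ and $h_k$ to be its endpoints. The arc of $v$ between $h_{j-1}$ and $h_j$ has bounded length and is uniformly close to $\gamma_j$. So each edge of $v$ belongs to boundedly many of these arcs. The sum is therefore at most a constant times the cost of $v$.
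\end{proof}

Fix $r=3r_0r_1$ and $R=2(r+r_1)$.

\begin{definition}\label{def:core}
A \emph{core} of $s\in P$ is an element $q\in\T_r^P\,s\,\T_r^P$ for which $\|q\|$ is least. The core of $s\in W-P$ is $1$. Let $\phi=s_1\cdots s_k$ be a shortest factorization over $P\cup W$, and let $q_j$ be a core of $s_j$. For these choices, $\tw(\phi)$ is the least total weight of twist words $\tau_0,\dots,\tau_k$, each of size at most $R$, such that
\begin{equation}\label{eq:twist}
\phi=\tau_0\,q_1\,\tau_1\cdots q_k\,\tau_k .
\end{equation}
\end{definition}

\begin{theorem}[Distance Formula]\label{thm:formula}
There is a constant $C$ such that, for every $\phi\in\Out(F_3)$, every shortest factorization of $\phi$ and every choice of cores,
\[
\frac1C\,|\phi|\ \le\ k+\sum_{j=1}^k\|q_j\|+\tw(\phi)\ \le\ C\,|\phi| .
\]
\end{theorem}

\begin{proof}
The left inequality follows from \eqref{eq:twist} and Proposition~\ref{prop:P}.

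For the right inequality, put $\gamma_j=s_1\cdots s_j$. Take $h_j$ from Theorem~\ref{thm:additive}, and put $d_j=d(h_{j-1},h_j)$. Since $k\le3|\phi|$, we have $\sum(1+d_j)\preceq|\phi|$.

Suppose that $s_j\in P$, and let $Q=\gamma_{j-1}P=\gamma_jP$. By Corollary~\ref{cor:path}(2),
\[
\pi_Q(h_{j-1})\in\gamma_{j-1}\T_r^P\qquad\text{and}\qquad\pi_Q(h_j)\in\gamma_j\T_r^P .
\]
So $\pi_Q(h_{j-1})^{-1}\pi_Q(h_j)$ belongs to $\T^P_rs_j\T_r^P$. Its length in $P$ is $\preceq d_j$. By the minimality of the core and Proposition~\ref{prop:P},
\[
1+|q_j|\asymp1+\|q_j\|\preceq1+d_j .
\]
This also holds when $s_j\in W-P$. Summing gives $k+\sum\|q_j\|\preceq|\phi|$.

In both cases $h_{j-1}^{-1}h_j=\sigma_jq_j\sigma_j'$ for twist words $\sigma_j,\sigma_j'$ of size at most $r+r_1$. By Corollary~\ref{cor:weights} we can take their weights to be $\preceq1+d_j+|q_j|\preceq1+d_j$. Then $\tau_j=\sigma_j'\sigma_{j+1}$, with $\sigma_0'$ and $\sigma_{k+1}$ empty, is a solution of \eqref{eq:twist} of total weight $\preceq|\phi|$.
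\end{proof}

\section{Computing Quasigeodesics}\label{sec:algorithm}

For fixed $r$, the number of twist words of size $r$ and weight at most $B$ is polynomial in $B$. So the preceding results confine an efficient path to a graph of polynomial size, which we can search. We test equalities with Schleimer's polynomial-time solution of the word problem in $\Out(F_n)$ \cite[Section 6]{Schleimer}. In this section $r$ denotes various constants.

A \emph{spelled word} is a word in the nontrivial elements of $P\cup W$, in which each letter from $P$ is given as a word in $X_P$. We identify it with the path from $1$ that it labels in $\hG$. Write $\ell(u)$ for the total number of generators from $X$ in a spelled word $u$. Let $\A(u,r,B)$ consist of $W$ and of all products of at most $r$ factors, each of which is a letter of $u$ lying in $P$, the inverse of such a letter, or a power $x^k$ with $x\in X_P$ and $|k|\le B$. For fixed $r$, this subset of $P\cup W$ can be listed, with spellings, in time polynomial in $\ell(u)+B$.

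\begin{lemma}\label{lem:local}
Fix $D$. Given a spelled word $u$ with at most $D$ letters, one can compute $\hd(1,u)$ in time polynomial in $\ell(u)$.
\end{lemma}

\begin{proof}
Take a geodesic from $1$ to $u$. If one of its edges lies in a coset $Q$, then no other does. The endpoints of that edge are also joined by a path of length at most $2D$, made of $u$ and the rest of the geodesic. By Corollary~\ref{cor:path}, the label of the edge is a product of at most $r=2r_0D$ factors of the kind allowed in $\A$, though with no bound on the exponents.

Substitute these products into the geodesic word and apply Corollary~\ref{cor:weights}. We get a word for $u$ with $\hd(1,u)$ letters, all in $\A(u,r,B)$, where $B\preceq1+\ell(u)$. So it suffices to try all words of at most $D$ letters in this alphabet.
\end{proof}

\begin{theorem}\label{thm:algorithm}
There are a constant $C$ and a polynomial-time algorithm with the following property. Given a word in $X$, the algorithm returns a word for the same element of $\Out(F_3)$, every subword $w$ of which has at most $C|w|$ letters.
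\end{theorem}

\begin{proof}
Let $\lambda$ be the constant of Theorem~\ref{thm:efficient}. By the local-to-global principle in hyperbolic spaces \cite[Chapter 3]{CDP}, there are $D$ and $\lambda'$ such that a path in $\hG$ is a $\lambda'$-quasigeodesic whenever all its subpaths of length at most $D$ are $\lambda$-quasigeodesics. Call a path with this local property \emph{straight}.

By Propositions~\ref{prop:P} and~\ref{prop:projection} there is $C_1\geq1$ such that any spelling of a nontrivial $p\in P$ can be converted in polynomial time into a \emph{short spelling}, of length at most $C_1|p|$. Put $C=C_1\lambda$.

Let the input be $x_1\cdots x_M$, and put $\phi_t=x_1\cdots x_t$. We construct, for $t=0,\dots,M$, a straight spelled word $u_t$ for $\phi_t$ with $\ell(u_t)\le C|\phi_t|$. Let $u_0$ be empty. Given $u_{t-1}$, append at most three letters spelling $x_t$. The result is a spelled word $u$ for $\phi_t$ with $\ell(u)\le CM+3$. It is a quasigeodesic whose constant depends only on $\lambda'$.

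Let $v$ be the path from $1$ to $\phi_t$ provided by Theorem~\ref{thm:efficient}. We do not know $v$, but we can list candidates for its vertices and labels.

By Theorem~\ref{thm:fellow}, each vertex of $v$ has the form $y\tau$, where $y$ is a vertex of $u$ and $\tau$ is a twist word of bounded size. All vertices of $u$ and $v$ have word length $\preceq M$. So by Corollary~\ref{cor:weights} we may take $\tau$ to have weight $\preceq M$.

It follows that each label of $v$ has the form $\tau^{-1}u'\tau'$, where $u'$ is a subword of $u$ or $u^{-1}$. Since $u$ is a quasigeodesic, $u'$ has boundedly many letters. The label has word length $\preceq M$. If it lies in $P$, apply Corollary~\ref{cor:path} with $Q=P$ to the path spelled by $\tau^{-1}u'\tau'$, and then apply Corollary~\ref{cor:weights}. We conclude that every label of $v$ belongs to $\A(u,r,B)$, where $r$ is a constant and $B\preceq M$.

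Form the finite subgraph of $\hG$ with these candidate vertices and these candidate labels. Give each label a short spelling, and let the length of that spelling be the price of the edge. The graph can be built in polynomial time. It contains the straight path $v$, whose total price is at most $C_1\lambda|\phi_t|=C|\phi_t|$.

Let $u_t$ be a straight path of least price from $1$ to $\phi_t$ in this graph. To find it, run a shortest path algorithm whose states record the last $D$ edges traversed, or all of them if there are fewer. There are polynomially many states, and Lemma~\ref{lem:local} decides which of them are $\lambda$-quasigeodesics. This completes the inductive step. The constants $C$, $\lambda$ and $\lambda'$ are the same at every step, so the whole construction takes polynomial time.

We now have a procedure which replaces any word $w$ by an equivalent word with at most $C|w|$ letters. Apply it to every subword of the input. If it shortens one, make the replacement and start again. After at most $M$ replacements no subword is shortened, and the word has the required property.
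\end{proof}

Changing generators alters only the constant, so the theorem holds for every finite generating set of $\Out(F_3)$.

\section{Future Directions}\label{sec:future}

The main question is whether these results hold for $n\ge4$. Theorem~\ref{thm:equations} and Corollary~\ref{cor:sweep} hold in all ranks, and we used rank three in two places. In Proposition~\ref{prop:P} we used that $\Aut(F_2)$ is virtually a mapping class group. In Proposition~\ref{prop:projection} we used that nonconjugate corank one factors meet in cyclic groups. In higher rank they can share a nonabelian free factor, and the polynomially many twist words are replaced by exponentially many elements. Is word length in $\Out(F_n)$ still approximable within a constant factor in polynomial time? The first case to settle is $\Aut(F_3)$.

It would also be useful to have a closed expression for $\tw(\phi)$. Is it comparable to a sum of relative twisting numbers, in the sense of \cite{CP}, over a suitable family of primitive elements and intervals of the geodesic?

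\end{document}
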